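\documentclass[a4paper, 12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\M}{\mathbf M}
\newcommand{\Q}{\mathbf Q}
\newcommand{\bQ}{\overline{\mathbf Q}}
\newcommand{\zz}{\mathbf z}
\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Exact asymptotics and limit shape of the small shocks generated by integrated fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inviscid Burgers equation in $\R^d$ whose initial potential is an isotropic integrated fractional Brownian motion with parameter $H$. The mean number per unit length of shocks larger than $m$ is shown to be asymptotic to $\Lambda m^{-H}$ as $m\to0$. This one constant $\Lambda$ determines, by an explicit formula, the asymptotics in every codimension, including those of the mass function of the adhesion model. We also find the limit law of the shape of a small cluster. For $H=1/2$ and all $d\ge2$, we disprove the conjecture of Le Doussal, Rosso, and Wiese that the velocity along a line is a L\'evy process.
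\end{abstract}

\section{Introduction and main results}
A persistence probability is the probability that a random process stays on one side of a barrier over a large set; see \cite{AS} for a survey. A central example is the integral of a fractional Brownian motion (FBM) with parameter $H\in(0,1)$. On $[-T,T]$, its persistence exponent is $1-H$ \cite{M17}. On $[0,T]$, the exponent is not known for $H\neq1/2$. Its behavior near $H=0$ and $H=1$ was found by Aurzada and Kilian \cite{AK}; see also \cite{MK,M25}.

As recalled in \cite{AK}, these problems come from the work of She, Aurell, and Frisch \cite{SAF} and Sinai \cite{Sinai} on the inviscid Burgers equation. There, a particle escapes all shocks if the initial potential persists above a tangent parabola. The present paper deals with the question behind the persistence problem, namely the statistics of the small shocks, in any dimension.

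Fix $d\ge1$ and $H\in(0,1)$, and put $\gamma:=1+H$. Let $I$ be the centered Gaussian field on $\R^d$ with
\[
\E[I(y)I(y')]=c\int_{\R^d}(e^{i\zeta\cdot y}-1-i\zeta\cdot y)(e^{-i\zeta\cdot y'}-1+i\zeta\cdot y')\,\frac{\dd\zeta}{|\zeta|^{d+2\gamma}},
\]
normalized by $\E[(\partial_1I(e_1))^2]=1$. It is continuously differentiable, and on each line through the origin it is an integrated FBM. Consider the vanishing viscosity solution of $\partial_tu+(u\cdot\nabla)u=0$ with initial velocity $\nabla I$. By self-similarity, it is enough to look at time $1$. Let
\[
S(x):=\operatorname*{argmin}_{y\in\R^d}\Big(\frac{|y|^2}2+I(y)-x\cdot y\Big).
\]
For almost every $x$, this set is a single point $q(x)$, and the velocity is $x-q(x)$. The remaining $x$ are the shocks. In the (geometrical) adhesion model of cosmology \cite{VDFN,VB}, the matter that starts in the convex hull of $S(x)$ forms a cluster at $x$.

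For $1\le k\le d$, write $x=(x',x'')\in\R^k\times\R^{d-k}$ and $\pi x:=x'$. Let $V_k(x)$ be the $k$-dimensional volume of the convex hull of $\pi S(x)$. Almost surely, for almost every $x''$, the inequality $V_k(x)>0$ forces $S(x)$ to have exactly $k+1$ points (Lemma~\ref{lem:limit}). We define
\[
N_k(m):=\E\int_{\R^{d-k}}\#\big\{x': V_k(x)>m,\ S(x)\text{ has barycenter in }[0,1)^d\big\}\dd x''.
\]
Thus $N_1(m)$ is the mean number, per unit length of a line, of shocks at which the longitudinal velocity drops by more than $m$. The {\it mass function} $N_d(m)$ is the mean number per unit volume of clusters of mass larger than $m$. For $d=3$, the cases $k=1,2,3$ correspond to walls, filaments, and nodes.

For $d=1$, the power law $m^{-H}$ was observed numerically in \cite{SAF}. Vergassola, Dubrulle, Frisch, and Noullez \cite{VDFN} conjectured the same exponent for the mass function in every dimension. Further simulations can be found in \cite{VB}, together with the case of separable potentials, which reduces to $d=1$ and produces logarithmic factors. For $d=1$ and $H=1/2$, the velocity is a L\'evy process \cite{Bertoin,CD}, and $N_1(m)\sim\sqrt{2/\pi}\,m^{-1/2}$. For $d=1$ and general $H$, the particles outside the shocks form a set of dimension $H$ \cite{M17}. We refer to \cite{BK} for a review. Our first main result gives the exact asymptotics of all $N_k$.

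\begin{theorem}\label{theo:count}
There is a constant $\Lambda=\Lambda(d,H)\in(0,\infty)$ such that, for every $k=1,\dots,d$,
\[
N_k(m)\sim c_{k,H}\,\Lambda^k\,m^{-H}\Big(\ln\frac1m\Big)^{k-1},\qquad m\to0,
\]
where
\[
c_{k,H}:=\frac{H^{k-1}}{(k-1)!\,(k!)^H}\prod_{j=1}^k\frac{\Gamma(\frac12)\,\Gamma(\frac{j+1+H}2)}{\Gamma(\frac j2)\,\Gamma(1+\frac H2)}.
\]
\end{theorem}

We do not compute $\Lambda$. However, $c_{1,H}=1$, so the shocks on a line determine the asymptotics of the mass function with no free parameter.

The second result describes the region from which a small cluster collects its mass. Call an ordering $z_0,\dots,z_k$ of a finite set {\it admissible} if, for each $i\ge1$, the point $z_i$ belongs to a closest pair in $\{z_0,\dots,z_i\}$. Let $z_{p(i)}$ be its partner, with the smallest index in case of ties, and put $w_i:=z_i-z_{p(i)}$. Then $|w_1|\ge\dots\ge|w_k|$.

\begin{theorem}\label{theo:shape}
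Draw a set $S(x)$ from the normalized intensity measure of the clusters counted by $N_d(m)$, and choose one of its admissible orderings uniformly. As $m\to0$, the following four objects converge jointly in law to independent limits.
\begin{itemize}
\item[(a)] The map $p$. The limit is uniform on the $d!$ maps with $p(i)<i$.
\item[(b)] The vector $(\ln|w_i|/\ln m)_{i\le d}$. The limit is the increasing rearrangement of a uniform point of $\{\alpha\in[0,1]^d:\sum\alpha_i=1\}$.
\item[(c)] The directions $(w_i/|w_i|)_{i\le d}$. The limit has density proportional to $|\det(\omega_1,\dots,\omega_d)|^{1+H}$ with respect to independent uniform directions.
\item[(d)] The ratio $V_d(x)/m$. The limit has density $Hy^{-1-H}$ on $(1,\infty)$.
\end{itemize}
\end{theorem}

So, for $d\ge2$, a typical small cluster comes from a simplex whose $d$ length scales are different random powers of its mass.

The third result concerns $H=1/2$. Le Doussal, Rosso, and Wiese \cite{LRW} conjectured that this case is exactly solvable in every dimension, with independent shocks along each line, so that the velocity along a line is again a L\'evy process. The homogeneous version of this process is obtained by sampling the base point $x$. The restriction of $\Prob\otimes\dd x$ to $\{q(x)\in[0,1)^d\}$ is a probability measure (Lemma~\ref{lem:limit}), and under it we put
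\[
X_t:=q(x+te_1)-q(x),\qquad t\ge0 .
\]
The corresponding increment of the velocity is $te_1-X_t$.

\begin{theorem}\label{theo:levy}
For $H=1/2$ and every $d\ge2$, the process $X$ is not a L\'evy process.
\end{theorem}

Our argument uses a transversal component of $X$. It does not decide whether the longitudinal component alone is a L\'evy process.

We next introduce the objects used in the proofs and describe the method. Theorems~\ref{theo:count} and~\ref{theo:shape} are proved in Section~\ref{sec:small}, and Theorem~\ref{theo:levy} in Section~\ref{sec:brown}.

\subsection*{Transformation to positive temperature; ideas of the proofs}
We write $B_r$ for the ball of radius $r$ around $0$. The constants $c,C>0$ may depend on $d$, $H$, and fixed test functions, but never on the parameters $a,\beta$ below.

Let $W$ be white noise on $\R^d\times(0,\infty)$ with control measure $t^{-d-1}\dd u\dd t$, and let $\|\cdot\|$ be the corresponding $L^2$-norm. Fix a smooth radial function $\psi\ge0$, $\psi\not\equiv0$, supported in $B_1$, and put $\psi_{u,t}(y):=t^\gamma\psi((y-u)/t)$. A comparison of spectral densities shows that, after normalizing $\psi$, we may take
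\[
I(y)=\int\big(\psi_{u,t}(y)-\psi_{u,t}(0)-y\cdot\nabla\psi_{u,t}(0)\big)\,W(\mathrm du,\mathrm dt).
\]
Shifting $W$ by $\eta\in L^2$ adds $\tilde h_\eta(y):=\E[I(y)W(\eta)]$ to $I$. If $\eta$ has compact support, then $\tilde h_\eta$ differs by an affine function from the smooth, compactly supported function
\[
h_\eta(y):=\int\psi_{u,t}(y)\,\eta(u,t)\,t^{-d-1}\dd u\dd t .
\]

For $a\in(0,1]$ and $\beta\ge1$, define
\[
g(y):=\frac a2|y|^2+I(y)-x\cdot y-\kappa,\qquad \M_0:=a^{-d}\,\Prob\otimes\mathrm dx,\qquad \M:=\M_0\otimes\mathrm d\kappa .
\]
We write $\M[\cdot]$ for integrals. Lebesgue measure in $(x,\kappa)$ absorbs affine functions. Hence $(g,W)$ is invariant under translations and orthogonal maps of $\R^d$, and affine terms may be ignored whenever we shift the noise or split it into independent parts. Put
\begin{gather*}
Z(A):=\int_Ae^{-\beta g(y)}\dd y,\qquad Z:=Z(\R^d),\qquad \lambda(y):=\beta e^{-\beta g(y)},\\
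G(A):=Z(A)/Z,\qquad G(A\,|\,A'):=Z(A\cap A')/Z(A').
\end{gather*}
We write $G^{\tilde g}$ if $g$ is replaced by $\tilde g$. Our main objects are the functions
\begin{equation}\label{eq:rho}
\rho_k^\beta(z_0,\dots,z_k):=\M\Big[e^{-Z}\prod_{i=0}^k\lambda(z_i)\Big]=k!\,\beta^k\,\M_0\Big[\prod_{i=0}^k\frac{e^{-\beta g(z_i)}}Z\Big].
\end{equation}
For large $\beta$, the factor $e^{-Z}$ approximates the indicator of the persistence event $\{g\ge0\}$, and $\lambda(z_i)$ forces $g$ to touch zero at $z_i$. We will see that $\rho_0^\beta=1$. Thus $\Q:=e^{-Z}\lambda(0)\,\M$ is a probability measure, under which $Z$ is standard exponential. Let
\[
\mu_{a,\beta}(\mathrm dy):=\rho_1^\beta(0,y)\dd y=\beta\,\Q[G(\mathrm dy)].
\]
For $0<r\le1$, the map
\begin{equation}\label{eq:scaling}
g\mapsto r^{-\gamma}\big(g(r\,\cdot)-d\beta^{-1}\ln r\big),
\end{equation}
together with the dilation of $W$, sends $\Q$ with parameters $(1,\beta)$ to $\Q$ with parameters $(r^{2-\gamma},\beta r^\gamma)$. If $h-\tilde h_\eta$ is affine and $h$ vanishes at $z_0,\dots,z_{k-1}$, Gaussian integration by parts gives
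\begin{equation}\label{eq:ibp}
\int h(y)\,\rho_k^\beta(z_0,\dots,z_{k-1},y)\dd y=\M\Big[W(\eta)\,e^{-Z}\prod_{i<k}\lambda(z_i)\Big].
\end{equation}
In our applications, both sides converge absolutely by Lemmas~\ref{lem:conc} and~\ref{lem:tree}.

The idea is that a point $z_k$ very close to $z_{p(k)}$ contributes to $\rho^\beta_k$ a factor proportional to $|w_k|^{-d-\gamma}$, with a constant that does not depend on the other points. By \eqref{eq:ibp}, this is a statement about the mean of a linear functional of the persistent field. We prove an a priori bound first. Then we show that, given the noise outside a small box, the field inside is comparable with a fixed reference field. Comparison up to constants suffices to identify the means, because linear functionals are concentrated under both laws. The concentration comes from the following known result.

\begin{lemma}\label{lem:conc}
Let $\Q'$ be a probability measure with a density with respect to the product of $\Prob$ and a finite-dimensional Lebesgue measure. Suppose that this density is a jointly log-concave function of the Lebesgue variables and of a continuous Gaussian field that is linear in $W$. Then, for all $\eta\in L^2$,
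\[
\operatorname{Var}_{\Q'}W(\eta)\le\|\eta\|^2,\qquad \Q'[e^{W(\eta)}]\le\exp\big(\Q'[W(\eta)]+\|\eta\|^2/2\big).
\]
\end{lemma}
Indeed, by Pr\'ekopa's theorem \cite{Prekopa}, the law of $W(\eta)$ has a log-concave density with respect to its Gaussian law. The variance inequality of Brascamp and Lieb \cite{BL} applies to this law and to its exponential tilts. In particular, the lemma applies to $\Q$.

Several other tools are borrowed. The functional $1/Z$ was introduced into persistence problems by Molchan \cite{M99}, and Cameron--Martin shifts are used as in \cite{AD}. The integration over $\kappa$ in \eqref{eq:rho} is modeled on Liouville field theory \cite{DKRV}, and randomly placed grids are familiar from \cite{NTV}. The closest work on the local picture at an extremum is that of M\"onch \cite{Moench} on rough FBM.

\section{Proofs for the case of small shocks}\label{sec:small}
We begin by relating $\rho_k^\beta$ to the shocks. For $\zz=(z_0,\dots,z_k)$, let
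\[
\Delta(\zz):=\big|\det\big(\pi(z_1-z_0),\dots,\pi(z_k-z_0)\big)\big| .
\]
Fix $\gamma'\in(\gamma,2)$. By scaling and Borell's inequality, $\Xi:=\sup_y|I(y)|/(1+|y|)^{\gamma'}$ has Gaussian tails.

\begin{lemma}\label{lem:limit}
\begin{itemize}
\item[(a)] We have $\rho_0^\beta=1$, that is, $\M_0[G(A)]=|A|$ for all Borel sets $A$. Likewise, $\E\,|\{x:q(x)\in A\}|=|A|$.
\item[(b)] Let $a=1$ and $1\le k\le d$. For almost every $(W,x'')$, all sets $S(x',x'')$ have at most $k+1$ points. If $F$ is continuous with compact support in $\{\Delta>0\}$, then
\[
\lim_{\beta\to\infty}\int F\,\Delta\,\rho_k^\beta\dd\zz=\E\int\sum_{x'}\ \sum_{\zz\in S(x)^{k+1}}F(\zz)\dd x''.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) Put $x=a\hat x$, so that $g(y)=a|y-\hat x|^2/2+I(y)+\text{const}$. Distinguishing whether $\Xi\le|\hat x|^{1-\gamma'/2}$ or not, we see that $\E[G(\{y:|y-\hat x|>\eps|\hat x|\})]$ decays faster than any power of $|\hat x|$, for each $\eps>0$. Hence $\M_0[G(B_R)]\sim|B_R|$ as $R\to\infty$. Since $\M_0[G(\cdot)]$ is translation invariant, it is Lebesgue measure. The same argument applies to the Dirac measure at $q(x)$.

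(b) Take $k+2$ closed rational balls with disjoint doubles. The differences between the minima of $g$ over these balls form a Lipschitz function of $x'\in\R^k$ with values in $\R^{k+1}$, so its range is a null set. For each ball there is an $h_\eta$ that equals $1$ on it and $0$ on the others. Resampling the noise in these directions translates the range by a nondegenerate Gaussian vector. Hence the range almost never contains $0$, which proves the first claim.

By a partition of unity, we may assume that $F$ is supported in the interior of a product $A_0\times\dots\times A_k$ of small disjoint closed balls, on which the matrix defining $\Delta$ is close to a fixed invertible matrix. Fix $(W,x'')$ and put $t_i:=\ln(Z(A_i)/Z(A_0))$. Then $\nabla_{x'}t_i=\beta\pi(\bar z_i-\bar z_0)$, where $\bar z_i\in A_i$ is the mean of $G(\cdot\,|A_i)$. So $x'\mapsto t/\beta$ is a diffeomorphism of $\R^k$, bi-Lipschitz uniformly in $\beta$. It converges to $(\min_{A_0}g-\min_{A_i}g)_{i}$, which therefore has a unique zero $x'_*$. By \eqref{eq:rho}, the integral over $x'$ that we have to study equals
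\begin{equation}\label{eq:change}
\int_{\R^k}\frac{k!\,e^{\sum t_i}}{(1+\sum e^{t_i})^{k+1}}\;G\Big(\bigcup_iA_i\Big)^{k+1}\;\frac{\int F\Delta\prod_iG(\mathrm dz_i|A_i)}{\Delta(\bar\zz)}\dd t .
\end{equation}
The first factor is a probability density and the others are bounded. For fixed $t$, we have $x'\to x_*'$.

If the common minimum over the $A_i$ at $x_*'$ is not the global one, the second factor tends to $0$. Otherwise, $S(x_*',x'')$ consists of one point $z_i$ in each $A_i$, and the third factor tends to $F(\zz)$. If $F(\zz)\ne0$, these are interior points, and the second factor tends to $1$. This is the asserted limit.

Finally, $G(\bigcup A_i)\le Ce^{-|x|}$ for $|x|\ge C(1+\Xi)$, by comparison with a unit ball lying further out in the direction of $x$. So we may integrate \eqref{eq:change} over $(W,x'')$ by dominated convergence.
\end{proof}

For $\bs\in\mathbf Z^k$ with $s_1\le\dots\le s_k$, let $n(\bs):=s_1+\dots+s_k$. Let $\mathcal A(\bs)$ be the set of tuples of $k+1$ distinct points having an admissible reordering with
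\begin{equation}\label{eq:scales}
e^{-2}<e^{s_i}|w_i|\le e^{-1},\qquad i=1,\dots,k.
\end{equation}
The next lemma is the a priori bound. It also says that local events that are rare under $\Q$ stay rare in the presence of further points.

\begin{lemma}\label{lem:tree}
Let $1\le k\le d$. There are $c_0,\eps\in(0,1)$ with the following property. Let $r\le c_0e^{-s_k}$, and let $\Phi\in[0,1]$ depend only on $g$ on $B_r$ and on $W$ on $B_r\times(0,r)$. Then, with $z_0=0$,
\[
\int_{\mathcal A(\bs)}\M\Big[\Phi\,e^{-Z}\prod_{i=0}^k\lambda(z_i)\Big]\dd z_1\cdots\mathrm dz_k\le C\,e^{\gamma n(\bs)}\,\Q[\Phi]^\eps .
\]
\end{lemma}
\begin{proof}
{\it Step 1: Patterns.} Fix a large integer $b=b(d)$. Cubes are $b$-adic, and inclusions between sets are meant up to boundaries. The {\it core} $R^\circ$ of a cube $R$ is the open concentric cube whose side is smaller by the factor $1-2/b$. Given a tuple $\zz$, a cube is {\it branching} if at least two of its children contain points of $\zz$. These children are called {\it branches}.

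Let $U$ be a very large cube. Call $\zz$ {\it good} if
\begin{itemize}
\item[(i)] all points lie in $U$,
\item[(ii)] two points at distance $\delta$ lie in the same cube of side $\ell$ whenever $\ell\ge b\delta$,
\item[(iii)] the points in each branch lie in its core.
\end{itemize}
Translate a given $\zz\in\mathcal A(\bs)$ so that $z_0$ is uniform in $U$. Then (i) fails with small probability, and (ii) fails for a given pair with probability at most $d/b$. Under (ii), the side of each branch lies in $[\delta/(b\sqrt d),b\delta)$ for one of the mutual distances $\delta$. For each of these boundedly many sides, a given point misses the cores with probability at most $2d/b$. So the translate is good with probability at least $1/2$. By translation invariance, the quantity in the lemma is at most
\begin{equation}\label{eq:good}
\frac2{|U|}\int_{\zz\in\mathcal A(\bs)\text{ good}}\M\Big[\Phi_{z_0}\,e^{-Z}\prod_{i=0}^k\lambda(z_i)\Big]\dd\zz,
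\end{equation}
where $\Phi_{z}$ is the translate of $\Phi$ to $z$.

The {\it pattern} of a good tuple is the list of its branches, each with the indices of the points in it. The smallest of these indices is the {\it label} of the branch. For $i\ge1$, let $R_i$ be the largest branch with label $i$, and let $\ell_i$ be its side. We treat $R_0=R_0^\circ:=\R^d$ as a further branch with label $0$. If a branch $R$ contains several points, let $D(R)$ be the largest branching cube in $R$. By (iii), every branch strictly inside $R$ lies in $R^\circ\cap D(R)$.

The number of $i\ge1$ with $\ell_i\ge\ell$ is one less than the number of occupied cubes of side $\ell$. The latter is at least $j+1$ if $\ell<|w_j|/\sqrt d$, and by (ii) it is at most $j$ if $\ell\ge b|w_j|$. Hence the $j$-th largest $\ell_i$ is comparable to $e^{-s_j}$. In particular, only boundedly many sides occur, and $\prod\ell_i^{-\gamma}\le Ce^{\gamma n(\bs)}$.

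\medskip
{\it Step 2: Summing over patterns.} Let $A_i$ be the core of the branch that contains only $z_i$, and let
\[
T_i:=R_i^\circ\setminus\bigcup\{R_j:R_j\subsetneq R_i\},\qquad i=0,\dots,k .
\]
The sets $T_i$ are disjoint and $A_i\subset T_i$. We claim that, for every $g$ and $z$,
\begin{equation}\label{eq:sum}
\sum_{\text{patterns}}\ \prod_{i\ge0}G(A_i|T_i)\le C\,G(U),\qquad\sum_{\text{patterns with }z\in A_0}\ \prod_{i\ge1}G(A_i|T_i)\le C .
\end{equation}
Let $R\supset R'$ be consecutive branches with label $i$. Then $T_i\cap R$ contains the disjoint sets $T_i\cap R'$ and $R^\circ\setminus D(R)$, and the first of these lies in $R^\circ\cap D(R)$. Therefore
\[
\frac{Z(T_i\cap R')}{Z(T_i\cap R)}\le G(D(R)\,|\,R^\circ).
\]
By telescoping, $G(A_i|T_i)$ is at most the product of $G(D(R)|R^\circ)$ over the branches $R$ with label $i$ that contain several points.

A pattern is built from the top. For each branch $R$ with several points, one chooses $D(R)$ and then distributes the indices among its children, which can be done in boundedly many ways. The sum of $G(D(R)|R^\circ)$ over the choices of $D(R)$ is at most the number of possible sides. For $R=R_0$ it is at most $C\,G(U)$. Summing from the bottom gives the first inequality in \eqref{eq:sum}. For the second, note that $z$ determines the cubes $D(R)$ with $R$ of label $0$ up to boundedly many choices.

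\medskip
{\it Step 3: One pattern.} For $i\ge1$, let $\eta_i$ be the indicator of
\[
\big\{(u,t):\operatorname{dist}(u,R_i^\circ)<\ell_i/(2b),\ \ \ell_i/(4b)<t<\ell_i/(2b)\big\},
\]
normalized in $L^2$. The variables $\xi_i:=W(\eta_i)$ are independent standard normal. The function $h_i:=h_{\eta_i}\ge0$ vanishes off $R_i$ and equals $c\ell_i^\gamma$ on $R_i^\circ$. We fix $g-\sum\xi_ih_i$ and the noise orthogonal to the $\eta_i$, and indicate the dependence on $\xi$ by a superscript.

The set $A_0$ has distance at least $ce^{-s_k}$ from $R_1,\dots,R_k$. So, for small $c_0$, the variable $\Phi_z$ with $z\in A_0$ does not depend on $\xi$. Each $h_j$ is constant on each $T_i$, and it is nonzero there only if $R_i\subset R_j$. Thus $G(A_i|T_i)$ and $Z(T_0)$ do not depend on $\xi$. Moreover, the map $\xi\mapsto(\ln Z^\xi(T_i))_{i\ge1}$ is affine and triangular, with diagonal entries $-c\beta\ell_i^\gamma$. It follows that
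\begin{equation}\label{eq:xi}
\int_{\R^k}\prod_{i\ge1}\beta Z^\xi(A_i)\,e^{-Z^\xi(T_i)/2}\dd\xi\le Ce^{\gamma n(\bs)}\prod_{i\ge1}G(A_i|T_i).
\end{equation}

The contribution of the pattern to \eqref{eq:good} can only increase if we integrate over all of $A_0\times\dots\times A_k$. Let $K\ge0$. We use
\[
e^{-Z^\xi}\le e^{-Z^\xi/2}\prod_{i\ge1}e^{-Z^\xi(T_i)/2}
\]
and distinguish two cases. If $\max|\xi_i|>K$, the density of $\xi$ is at most $e^{-K^2/2}$. We then use $Z^\xi\ge Z(T_0)$ and $\int\beta Z(A_0)e^{-Z(T_0)/2}\dd\kappa=2G(A_0|T_0)$. If $\max|\xi_i|\le K$, we bound the density by $1$. Since $Z^\xi$ decreases in each $\xi_i$, we then have $e^{-Z^\xi/2}\le Ce^{kK^2}\,\E_{\xi'}[e^{-Z^{\xi'}/2}]$ for an independent copy $\xi'$.

Now apply \eqref{eq:xi}, sum by \eqref{eq:sum}, and use Lemma~\ref{lem:limit}(a). This bounds \eqref{eq:good} by
\[
Ce^{\gamma n(\bs)}\big(e^{-K^2/2}+e^{kK^2}\,\Q[e^{Z/2}\Phi]\big).
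\]
By H\"older's inequality, $\Q[e^{Z/2}\Phi]\le C\,\Q[\Phi]^{1/3}$. It remains to choose $K$ with $e^{-(k+1/2)K^2}=\Q[\Phi]^{1/3}$.
\end{proof}

The case $k=1$, $\Phi=1$ gives
\begin{equation}\label{eq:mu}
\mu_{a,\beta}(\R^d\setminus B_r)\le Cr^{-\gamma},\qquad r>0 .
\end{equation}
Fix $\theta$ with $\max(1,2H)<\theta<\gamma$. By \eqref{eq:ibp} and \eqref{eq:mu},
\begin{equation}\label{eq:mean}
|\tilde h_\eta(y)|\le L\min(|y|^2,|y|^\theta)\ \text{ for all }y\quad\Longrightarrow\quad|\Q[W(\eta)]|\le CL .
\end{equation}

We now split off the noise in a box. Let $W^{\rm in}$ be the restriction of $W$ to $B_4\times(0,1)$, and put
\[
Y:=\int\psi_{u,t}\dd W^{\rm in},\qquad v:=g-Y .
\]
Then $Y$ vanishes off $B_5$, and $v$ is smooth on $B_3$. Under $\M$, the noise $W^{\rm in}$ is independent of $v$. Let $|v|_*$ be the norm of $v$ in $C^{d+2}(B_2)$. Consider the probability measure
\[
\bQ:=|B_1|^{-1}\one_{\{z\in B_1\}}\,e^{-Z}\lambda(z)\dd z\dd\M .
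\]
Given $z$, it is the translate of $\Q$ to $z$. Given $v$, the law of $(W^{\rm in},z)$ is
\begin{equation}\label{eq:cond}
\mathcal Z(v)^{-1}\one_{\{z\in B_1\}}\,e^{-Z(B_5)}\lambda(z)\dd z\dd\Prob,
\end{equation}
where $\mathcal Z(v)$ is the normalizing constant. This law depends only on $v$ on $B_5$.

\begin{lemma}\label{lem:tight}
For every $\delta>0$ there is $K$ such that, for all $a$ and all $\beta\ge K$,
\[
\bQ\big(\sup|Y|\le K,\ |v|_*\le K,\ \mathcal Z(v)\ge1/K\big)\ge1-\delta .
\]
\end{lemma}
\begin{proof}
Choose $\chi=h_\eta\ge0$ supported in $B_6$ with $\chi\ge1$ on $B_5$. The Cameron--Martin formula, Lemma~\ref{lem:conc}, and \eqref{eq:mean}, applied at each point of $B_6$, yield
\begin{equation}\label{eq:lower}
\M_0[G^{g-K\chi}(B_6)]\le|B_6|\,e^{CK},\qquad K\ge0 .
\end{equation}

Let $Y'$ be an independent copy of $Y$. If $|Y|$ and $|Y'|$ are bounded by $j$, then $v+Y'-2j\chi\le v+Y$, with equality off $B_6$. Hence $G^{v+Y}(B_1)\le G^{v+Y'-2j\chi}(B_6)$. By \eqref{eq:lower},
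\[
\bQ(j-1<\sup|Y|\le j)\;\Prob(\sup|Y'|\le j)\le Ce^{Cj}\,\Prob(\sup|Y|>j-1).
\]
The right-hand side is summable, so $\sup|Y|$ is tight under $\bQ$.

A derivative of $v$ of order at least two at $y\in B_3$ equals a bounded number plus $W(\eta)$, where $|\eta(u,t)|\le Ct^{\gamma-2}\one_{\{t>1,\,|u-y|<t\}}$. Then $\|\eta\|\le C$, and for $\theta'\in\{\theta,2\}$,
\[
|\tilde h_\eta(y')|\le C\int_1^\infty t^{2\gamma-2}\,(|y'|/t)^{\theta'}\,\frac{\dd t}t\le C|y'|^{\theta'} .
\]
These bounds hold for all translates of $\eta$. By \eqref{eq:mean} and Lemma~\ref{lem:conc}, the derivative has a bounded second moment under $\bQ$. By Sobolev's embedding, the suprema over $B_2$ of the derivatives of orders $2,\dots,d+2$ are tight.

So, with high probability, $|g(y)-v(0)-y\cdot\nabla v(0)|\le K_1$ on $B_2$. On this event,
\[
G(B_1)\le Ce^{\beta(2K_1-|\nabla v(0)|/2)}\,G(B_2).
\]
Since $\M_0[G(B_2)]=|B_2|$, the gradient $\nabla v(0)$ is tight. Further, $Z$ is standard exponential, and $\bQ[1-G(B_2)]\le C/\beta$ by \eqref{eq:mu}. Thus $\ln Z(B_2)$ is tight as $\beta\to\infty$, and so is $v(0)$.

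Finally, suppose that $|v|_*\le K$ and $\sup|Y|\le K$. Then $g-2K\chi\le0$ on $B_1$, so
\[
G^{g-2K\chi}(B_6)\ge\frac{|B_1|}{|B_1|+Z(\R^d\setminus B_5)}\ge c\,e^{-Z(\R^d\setminus B_5)} .
\]
The condition $|v|_*\le K$ confines $\kappa$ to an interval of length $2K$. By \eqref{eq:lower} and the independence of $Y$ and $v$, we get $\M[e^{-Z(\R^d\setminus B_5)};\,|v|_*\le K]\le C_K$. Consequently, $\bQ(|v|_*\le K,\ \mathcal Z(v)<1/K')\le C_K/K'$ for all $K'$.
\end{proof}

Let $\eta^z(u,t):=\eta(u-z,t)$. The following lemma is the comparison with a reference field.

\begin{lemma}\label{lem:local}
There is a linear functional $\Theta_\beta$, not depending on $a$, such that the following holds for all $\eta\in L^2$ supported in $B_1\times(0,1)$.
\begin{itemize}
\item[(a)] If $|v|_*\le K$ and $\mathcal Z(v)\ge1/K$, then $\bQ\big[\,|W(\eta^z)-\Theta_\beta(\eta)|\ \big|\ v\big]\le C_K\|\eta\|$.
\item[(b)] If $\beta\ge C$, then $|\Q[W(\eta)]-\Theta_\beta(\eta)|\le C\|\eta\|$.
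\end{itemize}
\end{lemma}
\begin{proof}
On $B_3$, the field $Y$ agrees with the stationary field $\bar Y:=\int_{\{t<1\}}\psi_{u,t}\dd W$. Put
\[
P(z):=e^{-\beta\bar Y(z)}\Big/\int_{z+B_1}e^{-\beta\bar Y(y)}\dd y .
\]
Since $\int_{B_{1/2}}P(z)\dd z\le1$, we have $\E[P(0)]\le C$. Define
\[
\Theta_\beta(\eta):=\E[P(0)W(\eta)]/\E[P(0)] .
\]
The weight $P(0)$ is log-concave in $\bar Y$. So Lemma~\ref{lem:conc} shows that $\Omega(z):=|W(\eta^z)-\Theta_\beta(\eta)|$ satisfies
\begin{equation}\label{eq:ref}
\E[P(z)\,\Omega(z)^2]\le C\|\eta\|^2 .
\end{equation}

The spectral density of $\bar Y$ is comparable to $(1+|\zeta|)^{-d-2\gamma}$, so its Cameron--Martin space is the Sobolev space of order $d/2+\gamma$. Hence, for $\tau\in[0,1]$, there is a shift of $W^{\rm in}$ that turns $v+Y$ into $\tau+Y$ on $B_2$. We can choose it affine in $\tau$ and of norm at most $C_K$. It changes $\Omega(z)$ by at most $C_K\|\eta\|$. The Cameron--Martin densities of these shifts have a common bound $\mathcal D$ with $\E[\mathcal D^2]\le C_K$.

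In \eqref{eq:cond}, we bound $e^{-Z(B_5)}$ by $e^{-Z(B_2)}$, apply the shift, and average over $\tau\in[0,1]$. For $z\in B_1$,
\[
\int_\R\beta e^{-\beta(\tau+Y(z))}\exp\Big(-\int_{B_2}e^{-\beta(\tau+Y)}\Big)\dd\tau=\frac{e^{-\beta Y(z)}}{\int_{B_2}e^{-\beta Y}}=:P'(z)\le P(z).
\]
This gives
\[
\mathcal Z(v)\,\bQ[\Omega(z)\,|\,v]\le\E\Big[\mathcal D\int_{B_1}\big(\Omega(z)+C_K\|\eta\|\big)P'(z)\dd z\Big].
\]
Since $\int_{B_1}P'\le1$, part (a) follows from the Cauchy--Schwarz inequality and \eqref{eq:ref}.

By (a) and Lemma~\ref{lem:tight}, we have $\Q(|W(\eta)-\Theta_\beta(\eta)|\le C\|\eta\|)\ge1/2$. As $\operatorname{Var}_\Q W(\eta)\le\|\eta\|^2$, part (b) follows from Chebyshev's inequality.
\end{proof}

By a {\it test function} we mean $f=h_\eta$, where $\eta\ge0$ is bounded and has compact support in $\{0<t<|u|<1\}$. Such an $f$ vanishes near $0$. Taking $\eta$ concentrated on small $t$, we see that test functions approximate every nonnegative continuous function with compact support in $B_1\setminus\{0\}$, uniformly and with supports in a common compact set. For $s\ge0$, put
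\[
\eta_s(u,t):=\eta(e^su,e^st),\qquad f_s(y):=h_{\eta_s}(y)=e^{-\gamma s}f(e^sy).
\]
The functions $\eta_0,\eta_1,\eta_2,\dots$ have the same norm, and their supports have bounded overlap. Hence
\begin{equation}\label{eq:bessel}
\Big\|\sum_jc_j\eta_j\Big\|^2\le C\sum_jc_j^2 .
\end{equation}

By Lemma~\ref{lem:limit}(b) with $k=1$ and by isotropy, $\mu_{1,\beta}$ converges vaguely on $\R^d\setminus\{0\}$ to an isotropic measure $\mu$ as $\beta\to\infty$. Let $\sigma$ be the uniform law on the unit sphere.

\begin{lemma}\label{lem:one}
There is $\vartheta\in(0,\infty)$ such that $\mu(f_j)\to\mu_*(f)$ as $j\to\infty$ for all test functions $f$, where, in polar coordinates, $\mu_*:=\vartheta\,r^{-1-\gamma}\dd r\,\sigma(\mathrm d\omega)$.
\end{lemma}
\begin{proof}
The function $\phi(s):=\mu(f_s)$ is bounded by \eqref{eq:mu}. For $a=e^{-(2-\gamma)s}$, the relations \eqref{eq:scaling} and \eqref{eq:ibp} give
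\[
\Q[W(\eta_j)]=\mu_{a,\beta}(f_j)\to\phi(s+j),\qquad\beta\to\infty .
\]
Apply Lemma~\ref{lem:local}(b) to finite sums $\sum c_j\eta_j$, once with this $a$ and once with $a=1$. By \eqref{eq:bessel},
\begin{equation}\label{eq:l2}
\sum_{j\ge0}(\phi(s+j)-\phi(j))^2\le C\qquad\text{for all real }s\ge0 .
\end{equation}
Along some sequence $T\to\infty$, the averages $T^{-1}\int_0^T\phi(s+j)\dd s$ converge to a number $\phi_*$ that does not depend on $j$. Averaging \eqref{eq:l2} gives $\sum_j(\phi(j)-\phi_*)^2\le C$. Thus $\phi(s+j)\to\phi_*$ as $j\to\infty$, for each $s$. In view of \eqref{eq:mu}, these limits define a Radon measure $\mu_*$ on $B_1\setminus\{0\}$. It is isotropic and satisfies $\mu_*(f_s)=\mu_*(f)$ for all $s\ge0$. So it has the stated form, with $\vartheta\ge0$.

To prove $\vartheta>0$, take $f$ supported in $B_1$ with $\|\eta\|=1$. As before, indicate the dependence on $\xi:=W(\eta)$ by a superscript. Since $e^{-Z}\int f\lambda=\partial_\xi e^{-Z^\xi}\ge0$, integration over $\xi\in[-L,L]$ gives
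\[
\mu_{a,\beta}(f)\ge ce^{-L^2/2}\,\M\big[\lambda(0)\big(e^{-Z^L}-e^{-Z^{-L}}\big)\big]\ge ce^{-L^2/2}\,\Q\big(\xi\le L,\ Z^{-L}\ge Z+1\big).
\]
The variables $\xi$, $Z$, and $\sup_{B_1}|g|$ are tight under $\Q$ as $\beta\to\infty$, uniformly in $a$, by \eqref{eq:mean} and Lemmas~\ref{lem:conc} and~\ref{lem:tight}. For a large $L$, we therefore have $g^{-L}\le-1$ on a fixed ball with probability at least $3/4$, and then $Z^{-L}\ge ce^\beta$. So the last probability is at least $1/2$ for large $\beta$. Hence $\inf_s\phi(s)>0$.
\end{proof}

From now on, $a=1$ unless we rescale. By Lemma~\ref{lem:tree}, we can fix a sequence $\beta\to\infty$ along which $\rho_k^\beta(0,z_1,\dots,z_k)\dd z_1\cdots\mathrm dz_k$ converges vaguely, on the tuples of distinct points, to a measure $\rho_k$. It satisfies
\begin{equation}\label{eq:apriori}
\rho_k(\mathcal A(\bs))\le Ce^{\gamma n(\bs)} .
\end{equation}
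For any map $p$ with $p(i)<i$, we can use $w_i=z_i-z_{p(i)}$ as coordinates. Let $\nu_{p,\bs}$ be the image of $e^{-\gamma n(\bs)}\rho_k$ under $\zz\mapsto(e^{s_i}w_i)_{i\le k}$. Let $\mathcal S_n$ be the set of integer vectors $\bs$ with $0\le s_1\le\dots\le s_k$ and $n(\bs)=n$. Its cardinality is of order $n^{k-1}$. The {\it gaps} of $\bs$ are $s_1,s_2-s_1,\dots,s_k-s_{k-1}$.

\begin{lemma}\label{lem:factor}
There are subsets $\mathcal S_n'\subset\mathcal S_n$ with $\#\mathcal S_n'/\#\mathcal S_n\to1$ such that, for every $p$ and every sequence $\bs^n\in\mathcal S'_n$, the gaps of $\bs^n$ tend to infinity and $\nu_{p,\bs^n}\to\mu_*^{\otimes k}$ vaguely on $(B_1\setminus\{0\})^k$.
\end{lemma}
\begin{proof}
For $k=1$, this is Lemma~\ref{lem:one}. Let $k\ge2$.

\medskip
{\it Step 1: Conditional means.} For a test function $h_\eta$ and arbitrary $(a,\beta)$, put
\[
E_j(v):=\bQ[W(\eta_j^z)\,|\,v]-\Q[W(\eta_j)] .
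\]
By Lemma~\ref{lem:conc} and Jensen's inequality, the $E_j$ have uniform Gaussian tails under $\bQ$. By Lemma~\ref{lem:local} and \eqref{eq:bessel}, we have $\sum_jE_j(v)^2\le C_K$ whenever $|v|_*\le K$, $\mathcal Z(v)\ge1/K$, and $\beta$ is large. With $\delta$ and $K$ as in Lemma~\ref{lem:tight}, the average of $\bQ[|E_j|]$ over $0\le j<J$ is therefore at most $\sqrt{C_K/J}+C\sqrt\delta$. Thus there are numbers $\delta(J)\to0$ and $\beta(J)$ with
\begin{equation}\label{eq:block}
\frac1J\sum_{j=0}^{J-1}\bQ[|E_j|]^{\eps/2}\le\delta(J)\qquad\text{for all }a\text{ and all }\beta\ge\beta(J).
\end{equation}

{\it Step 2: Removing the last point.} Fix $p$ and test functions $f^1,\dots,f^k$, with $f^k=h_\eta$. Let
\[
\mathcal T_k:=\int\rho_k^\beta(0,z_1,\dots,z_k)\prod_{i=1}^kf^i_{s_i}(w_i)\dd z_1\cdots\mathrm dz_k ,
\]
and define $\mathcal T_{k-1}$ likewise. Suppose that $J$ is large and all gaps of $\bs$ are at least $2J$. Put $z_*:=z_{p(k)}$ and $F:=\prod_{i<k}f^i_{s_i}(w_i)$. Where $F\ne0$, the function $f^k_{s_k}(\cdot-z_*)$ vanishes at $z_0,\dots,z_{k-1}$. So \eqref{eq:ibp} gives
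\begin{equation}\label{eq:peel}
\mathcal T_k-\mu_{1,\beta}(f^k_{s_k})\,\mathcal T_{k-1}=\int F\;\M\Big[\big(W(\eta_{s_k}^{z_*})-\Q[W(\eta_{s_k})]\big)\,e^{-Z}\prod_{i<k}\lambda(z_i)\Big].
\end{equation}
By translation invariance, we may fix $z_*$ anywhere and integrate over the other $k-1$ points. Write $s_k=lJ+j$ with $0\le j<J$, put $r:=e^{-lJ}$, and average $z_*$ over $B_r$. Note that $r\le e^{-J}e^{-s_{k-1}}$.

Let $F^0$ be $F$ with $z_*$ replaced by $0$, and let $n':=s_1+\dots+s_{k-1}$. Then
\[
|F^0|\le Ce^{-\gamma n'},\qquad|F-F^0|\le Ce^{-J}e^{-\gamma n'} .
\]
Both $F$ and $F^0$ are supported in boundedly many sets $\mathcal A(\bs')$, with $\bs'$ at bounded distance from $(s_1,\dots,s_{k-1})$. These sets are invariant under permutations of the points, so we can use Lemma~\ref{lem:tree} with $z_*$ as the distinguished point. The centered variable in \eqref{eq:peel} has Gaussian tails under the translate of $\Q$ to $z_*$. Applying the lemma to its level sets shows that replacing $F$ by $F^0$ costs at most $Ce^{-J}$.

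After this replacement, the points other than $z_*$ lie outside $B_{5r}$. Rescale by \eqref{eq:scaling}. The factors $\lambda$ of these points, and $e^{-Z(\R^d\setminus B_5)}$, are then functions of $v$. By \eqref{eq:cond}, we may therefore replace the centered variable by $E_j(v)$. This variable depends only on $g$ and $W$ within distance $6r$ of $z_*$, in the original scale. Apply Lemma~\ref{lem:tree} to its level sets, and use Jensen's inequality for the average over $z_*$. The remaining term is at most
\[
C\int_0^\infty\bQ(|E_j|>t)^\eps\dd t\le C\int_0^\infty\Big(\frac{\bQ[|E_j|]}t\Big)^{\eps/2}e^{-ct^2}\dd t\le C\,\bQ[|E_j|]^{\eps/2}=:\epsilon_k(s_k).
\]
Here $\bQ$ has the parameters $(r^{2-\gamma},\beta r^\gamma)$. It is essential that $\epsilon_k(s_k)$ does not depend on $s_1,\dots,s_{k-1}$.

\medskip
{\it Step 3: Averaging.} Iterating Step 2, we get
\[
\Big|\mathcal T_k-\prod_{i=1}^k\mu_{1,\beta}(f^i_{s_i})\Big|\le Ce^{-J}+C\sum_{i=2}^k\epsilon_i(s_i).
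\]
For fixed $n\ge J$ and large $\beta$, \eqref{eq:block} gives $\sum_{s=0}^n\epsilon_i(s)\le Cn\delta(J)$. Each value of $s_i$ occurs at most $(n+1)^{k-2}$ times in $\mathcal S_n$. Letting $\beta\to\infty$, we obtain
\[
\sum_{\bs\in\mathcal S_n,\ \text{gaps}\,\ge2J}\Big|\nu_{p,\bs}(f^1\otimes\dots\otimes f^k)-\prod_{i=1}^k\mu(f^i_{s_i})\Big|\le C\big(e^{-J}+\delta(J)\big)\,n^{k-1} .
\]
Only $O(Jn^{k-2})$ elements of $\mathcal S_n$ have a gap below $2J$. Together with Lemma~\ref{lem:one}, this shows that $\nu_{p,\bs}(f^1\otimes\dots\otimes f^k)\to\prod\mu_*(f^i)$ in probability when $\bs$ is uniform in $\mathcal S_n$. A diagonal argument over a countable dense family of test functions, together with \eqref{eq:apriori}, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theo:count} and \ref{theo:shape}]
By Lemma~\ref{lem:limit}(b) and translation invariance, $\Delta\,\rho_k$ is the intensity of the ordered tuples of minimizers, modulo translations. We give each admissible tuple the weight $1/\mathcal O$, where $\mathcal O$ is the number of admissible orderings of its points. Since $V_k=\Delta/k!$,
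\begin{equation}\label{eq:N}
N_k(m)=\int_{\zz\text{ admissible}}\frac{\Delta}{\mathcal O}\,\one_{\{\Delta>k!\,m\}}\dd\rho_k .
\end{equation}
Note that $\Delta=|\det(\pi w_1,\dots,\pi w_k)|$. We split \eqref{eq:N} according to $p$ and the vector $\bs$ in \eqref{eq:scales}. Put $L_m:=\ln(1/m)$. As $\Delta\le e^{-n(\bs)}$, only $n(\bs)\le L_m$ contributes, and by \eqref{eq:apriori} each $\bs$ contributes at most $Ce^{Hn(\bs)}$.

\medskip
{\it Negligible terms.} Suppose that $S(x)$ has its barycenter in $[0,1)^d$ and its diameter in $[R,2R]$, where $R\ge\sqrt d$. Comparing two minimizers at distance at least $R$ with their midpoint gives $\sup_{B_{3R}}|I|\ge R^2/16$. Moreover, $|x|\le3R+\sup_{B_{3R}}|\nabla I|$. For fixed $x''$, the convex hulls of the sets $\pi S(x)$ are subdifferentials of one convex function of $x'$, so they have disjoint interiors. Hence at most $CR^k/m$ of those under consideration have volume above $m$. Their contribution is at most $Cm^{-1}\exp(-cR^{2-2H})$. Thus the terms with $s_1<-\sqrt{L_m}$ contribute $o(1)$.

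The terms with $-\sqrt{L_m}\le s_1<0$ contribute $O(m^{-H}L_m^{k-3/2})$ if $k\ge2$, and $O(1)$ if $k=1$. The terms with $s_1\ge0$ and $n(\bs)<L_m-L$ contribute at most $Ce^{-HL}m^{-H}L_m^{k-1}$. For fixed $L$, the terms with $\bs\in\mathcal S_n\setminus\mathcal S_n'$ and $L_m-L\le n\le L_m$ contribute $o(m^{-H}L_m^{k-1})$.

\medskip
{\it Main terms.} In the remaining terms the gaps are large. Then every $(p,w)$ satisfying \eqref{eq:scales} gives an admissible tuple. Also $\mathcal O=2^k$, since an admissible ordering arises by removing, $k$ times, one of the two points of the unique closest pair. In the variables $\hat w_i=e^{s_i}w_i$, the term equals
\[
2^{-k}e^{Hn}\int\Delta(\hat w)\,\one_{\{\Delta(\hat w)>k!\,me^n\}}\prod_i\one_{\{e^{-2}<|\hat w_i|\le e^{-1}\}}\ \nu_{p,\bs}(\mathrm d\hat w).
\]
The parameter $me^n$ stays in $[e^{-L},1]$, and for each of its values the integrand is continuous $\mu_*^{\otimes k}$-almost everywhere. By Lemma~\ref{lem:factor} and a subsequence argument, replacing $\nu_{p,\bs}$ by $\mu_*^{\otimes k}$ changes the term by $o(e^{Hn})$, uniformly. This remains true if we insert a bounded, uniformly continuous function of the four objects in Theorem~\ref{theo:shape}, because $\ln|w_i|/\ln m=s_i/L_m+o(1)$.

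The bounds for the negligible terms with $s_1\ge-1$ also hold for $\mu_*^{\otimes k}$. We let $m\to0$ and then $L\to\infty$. Up to an error $o(m^{-H}L_m^{k-1})$, we may thus compute, for each of the $k!$ maps $p$, with the measure
\[
2^{-k}\,\Delta\,\one_{\{\Delta>k!\,m\}}\prod_{i=1}^k\mu_*(\mathrm dw_i)\qquad\text{on }\{1\ge|w_1|\ge\dots\ge|w_k|\}.
\]

Write $w_i=e^{-T\alpha_i}\omega_i$ with $|\omega_i|=1$ and $\sum\alpha_i=1$. Let $\upsilon$ be the law of the increasing rearrangement of a uniform point of the simplex. After summation over $p$, the measure becomes
\[
\Big(\frac\vartheta2\Big)^k\Delta(\omega)\,e^{HT}\,\frac{T^{k-1}}{(k-1)!}\,\one_{\{y>1\}}\dd T\,\upsilon(\mathrm d\alpha)\,\sigma^{\otimes k}(\mathrm d\omega),\qquad y:=\frac{\Delta(\omega)e^{-T}}{k!\,m}.
\]
Here $0\le T\le L_m$, and $T/L_m\to1$ for fixed $y$ and $\omega$. After division by $m^{-H}L_m^{k-1}$, the measure therefore converges in total variation to
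\begin{equation}\label{eq:limitmeasure}
\frac{(\vartheta/2)^k}{(k-1)!\,(k!)^H}\ y^{-1-H}\one_{\{y>1\}}\dd y\ \upsilon(\mathrm d\alpha)\ \Delta(\omega)^\gamma\,\sigma^{\otimes k}(\mathrm d\omega).
\end{equation}
For $k=d$, this proves Theorem~\ref{theo:shape}.

It remains to find the total mass of \eqref{eq:limitmeasure}. Let $\chi_j:=2^{\gamma/2}\Gamma(\frac{j+\gamma}2)/\Gamma(\frac j2)$ be the $\gamma$-th moment of the length of a standard Gaussian vector in $\R^j$. Gram--Schmidt orthogonalization of a Gaussian matrix gives
\[
\chi_d^k\int\Delta^\gamma\dd\sigma^{\otimes k}=\chi_1\cdots\chi_k .
\]
With $\Lambda:=\vartheta\chi_1/(2H\chi_d)$, the total mass equals
\[
\frac{H^{k-1}\Lambda^k}{(k-1)!\,(k!)^H}\prod_{j=1}^k\frac{\chi_j}{\chi_1}=c_{k,H}\,\Lambda^k .\qedhere
\]
\end{proof}

\section{Proofs for the case of Brownian velocity}\label{sec:brown}
In this section, $H=1/2$ and $d\ge2$. If $X$ were a L\'evy process, its cumulants could be computed both from its jumps and from its large deviations. We show that the two answers are incompatible.

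Up to terms that are affine in $y$ or in $y'$, the covariance of $I$ is $|y-y'|^3/12$. Hence $\nabla I(z)$ has the covariance matrix $\Sigma(z)=\frac12(|z|\,\mathrm{Id}+zz^{\top}/|z|)$. If $|z|=r$ and $z$ makes the angle $\varphi$ with $e_1$, then
\[
\mathcal J(z):=\frac12(e_1-z)\cdot\Sigma(z)^{-1}(e_1-z)=\frac r2-\cos\varphi+\frac{1+\sin^2\varphi}{2r}.
\]
Let $\Prob_0$ denote the probability measure under which $X$ was defined.

\begin{lemma}\label{lem:ldp}
For all $z$ in a neighborhood of $e_1$, the upper and lower limits of $t^{-1}\ln\Prob_0(|X_t/t-z|<\delta)$ as $t\to\infty$ both tend to $-\mathcal J(z)$ as $\delta\to0$.
\end{lemma}
\begin{proof}
Let $q_t$ be defined like $q$, with $I$ replaced by $I_t:=t^{-1/2}I$. By translation invariance, the unit cube in the definition of $\Prob_0$ can be replaced by any ball, after normalization. By scaling, the probability in question equals
\begin{equation}\label{eq:ld}
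|B_\delta|^{-1}\,\E\,\big|\{x:q_t(x)\in B_\delta,\ |q_t(x+e_1)-q_t(x)-z|<\delta\}\big| .
\end{equation}
Put $\zeta:=\Sigma(z)^{-1}(e_1-z)$.

For $x$ in the set in \eqref{eq:ld}, the points $y:=q_t(x)$ and $y':=q_t(x+e_1)$ satisfy $x=y+\nabla I_t(y)$ and $x+e_1=y'+\nabla I_t(y')$. So the volume of the set has bounded moments of all orders. The set is empty unless
\[
\sup_{|y|\le\delta,\ |y'-z|\le2\delta}\zeta\cdot\big(\nabla I_t(y')-\nabla I_t(y)\big)\ge2\mathcal J(z)-\delta|\zeta| .
\]
The largest variance in this supremum is $(2\mathcal J(z)+o(1))/t$ as $\delta\to0$. The inequalities of Borell and H\"older give the upper bound.

For the lower bound, let $h(y):=\E[I(y)\,\zeta\cdot\nabla I(z)]$. Its squared Cameron--Martin norm is $2\mathcal J(z)$, and we have $\nabla h(0)=0$ and $\nabla h(z)=e_1-z$. The third derivatives of $|y|^3$ are bounded, so the Hessian of $h$ is bounded by $C|\zeta|$. For $z$ near $e_1$, the function $|y|^2/2+h(y)$ is therefore uniformly convex, with gradient $0$ at $0$ and gradient $e_1$ at $z$. Consequently, there is $\delta'>0$ such that the set in \eqref{eq:ld} contains almost all of $B_{\delta'}$ whenever
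\[
\sup_y|I_t(y)-h(y)|/(1+|y|)^{\gamma'}\le\delta' .
\]
By the Cameron--Martin formula and symmetry, this event has probability at least $e^{-t\mathcal J(z)}\,\Prob(\Xi\le\delta'\sqrt t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:levy}]
Suppose that $X$ is a L\'evy process, and let $\Psi(\zeta):=\ln\E_0[e^{\zeta\cdot X_1}]$. By Cram\'er's theorem, which in its weak form needs no moment assumption \cite[Theorem~6.1.3]{DZ}, the sequence $X_n/n$ satisfies a weak large deviation principle whose rate function is the Legendre transform $\Psi^*$. By Lemma~\ref{lem:ldp}, we have $\Psi^*=\mathcal J$ near $e_1$. Now $\Psi=\Psi^{**}$, the function $\Psi^*$ is convex, and $\mathcal J$ has a nondegenerate minimum at $e_1$. So, for small $\zeta$, the value $\Psi(\zeta)$ is the local maximum of $\zeta\cdot z-\mathcal J(z)$ near $e_1$. Maximizing first over $r$, and writing $s=\sin\varphi$, we find
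\begin{align*}
\Psi(\tau e_1)&=1-\sqrt{1-2\tau}=\tau+\frac{\tau^2}2+\frac{\tau^3}2+\frac{5\tau^4}8+O(\tau^5),\\
\Psi(\tau e_2)&=\max_{s\text{ near }0}\Big(\sqrt{1-s^2}-\sqrt{(1+s^2)(1-2\tau s)}\Big)=\frac{\tau^2}4+\frac{3\tau^4}{16}+O(\tau^6).
\end{align*}
In the second line, the function to be maximized is $\tau s-s^2+\tau s^3/2+\tau^2s^2/2$ up to terms of order six, and its maximum is at $s=\tau/2+O(\tau^3)$. Thus the fourth cumulants of the first two coordinates of $X_1$ are $15$ and $9/2$. In terms of the L\'evy measure $\Pi$ of $X$,
\begin{equation}\label{eq:cumulants}
\int y_1^4\,\Pi(\mathrm dy)=15,\qquad\int y_2^4\,\Pi(\mathrm dy)=\frac92 .
\end{equation}

On the other hand, $\Pi$ is the intensity of the jumps of $X$. The first coordinate of $X$ is nondecreasing. A jump with $y_1>0$ occurs exactly when $S(x+te_1)$ consists of two points with different first coordinates, and it equals their difference. By Lemma~\ref{lem:limit}(b), such pairs have intensity $y_1\,\mu(\mathrm dy)$ per unit volume. By translation invariance, it makes no difference whether a pair is located by one of its points or by $q(x)$. Hence $\Pi(\mathrm dy)=y_1\,\mu(\mathrm dy)$ on $\{y_1>0\}$.

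Since $\mu$ is isotropic, we obtain, with independent standard normal variables $\xi_1,\xi_2$,
\[
\int y_2^4\,\Pi(\mathrm dy)\ge\int_{\{y_1>0\}}y_1y_2^4\,\mu(\mathrm dy)=\frac{\E[|\xi_1|\,\xi_2^4]}{\E[|\xi_1|^5]}\int_{\{y_1>0\}}y_1^5\,\mu(\mathrm dy)=\frac38\cdot15>\frac92 .
\]
This contradicts \eqref{eq:cumulants}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD}
F.~Aurzada and S.~Dereich.
\newblock Universality of the asymptotics of the one-sided exit problem for integrated processes.
\newblock {\em Annales de l'Institut Henri Poincar\'e Probabilit\'es et Statistiques}, 49:236--251, 2013.

\bibitem{AK}
F.~Aurzada and M.~Kilian.
\newblock Asymptotics of the persistence exponent of integrated fractional Brownian motion and fractionally integrated Brownian motion.
\newblock {\em Theory of Probability and its Applications}, 67, 2022. arXiv:2007.01254.

\bibitem{AS}
F.~Aurzada and T.~Simon.
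\newblock Persistence probabilities and exponents.
\newblock In {\em L\'evy matters V}, volume 2149 of {\em Lecture Notes in Mathematics}, pages 183--224. Springer, 2015.

\bibitem{BK}
J.~Bec and K.~Khanin.
\newblock Burgers turbulence.
\newblock {\em Physics Reports}, 447:1--66, 2007.

\bibitem{Bertoin}
J.~Bertoin.
\newblock The inviscid Burgers equation with Brownian initial velocity.
\newblock {\em Communications in Mathematical Physics}, 193:397--406, 1998.

\bibitem{BL}
H.~J. Brascamp and E.~H. Lieb.
\newblock On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation.
\newblock {\em Journal of Functional Analysis}, 22:366--389, 1976.

\bibitem{CD}
L.~Carraro and J.~Duchon.
\newblock \'Equation de Burgers avec conditions initiales \`a accroissements ind\'ependants et homog\`enes.
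\newblock {\em Annales de l'Institut Henri Poincar\'e Analyse Non Lin\'eaire}, 15:431--458, 1998.

\bibitem{DKRV}
F.~David, A.~Kupiainen, R.~Rhodes, and V.~Vargas.
\newblock Liouville quantum gravity on the Riemann sphere.
\newblock {\em Communications in Mathematical Physics}, 342:869--907, 2016.

\bibitem{DZ}
A.~Dembo and O.~Zeitouni.
\newblock {\em Large Deviations Techniques and Applications}.
\newblock Springer, second edition, 1998.

\bibitem{LRW}
P.~Le~Doussal, A.~Rosso, and K.~J. Wiese.
\newblock Shock statistics in higher-dimensional Burgers turbulence.
\newblock {\em EPL}, 96:14005, 2011.

\bibitem{M99}
G.~Molchan.
\newblock Maximum of a fractional Brownian motion: probabilities of small values.
\newblock {\em Communications in Mathematical Physics}, 205:97--111, 1999.

\bibitem{M17}
G.~Molchan.
\newblock The inviscid Burgers equation with fractional Brownian initial data: the dimension of regular Lagrangian points.
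\newblock {\em Journal of Statistical Physics}, 167:1546--1554, 2017.

\bibitem{M25}
G.~Molchan.
\newblock Persistence probabilities for fractionally integrated fractional Brownian noise.
\newblock Preprint, arXiv:2509.10265, 2025.

\bibitem{MK}
G.~Molchan and A.~Khokhlov.
\newblock Small values of the maximum for the integral of fractional Brownian motion.
\newblock {\em Journal of Statistical Physics}, 114:923--945, 2004.

\bibitem{Moench}
C.~M\"onch.
\newblock Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion.
\newblock Preprint, arXiv:2607.21374, 2026.

\bibitem{NTV}
F.~Nazarov, S.~Treil, and A.~Volberg.
\newblock The $Tb$-theorem on non-homogeneous spaces.
\newblock {\em Acta Mathematica}, 190:151--239, 2003.

\bibitem{Prekopa}
A.~Pr\'ekopa.
\newblock On logarithmic concave measures and functions.
\newblock {\em Acta Scientiarum Mathematicarum (Szeged)}, 34:335--343, 1973.

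\bibitem{SAF}
Z.-S. She, E.~Aurell, and U.~Frisch.
\newblock The inviscid Burgers equation with initial data of Brownian type.
\newblock {\em Communications in Mathematical Physics}, 148:623--641, 1992.

\bibitem{Sinai}
Ya.~G. Sinai.
\newblock Statistics of shocks in solutions of inviscid Burgers equation.
\newblock {\em Communications in Mathematical Physics}, 148:601--621, 1992.

\bibitem{VB}
P.~Valageas and F.~Bernardeau.
\newblock Density fields and halo mass functions in the geometrical adhesion toy model.
\newblock {\em Physical Review D}, 83:043508, 2011.

\bibitem{VDFN}
M.~Vergassola, B.~Dubrulle, U.~Frisch, and A.~Noullez.
\newblock Burgers' equation, Devil's staircases and the mass distribution for large-scale structures.
\newblock {\em Astronomy and Astrophysics}, 289:325--356, 1994.

\end{thebibliography}
\end{document}
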